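\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}\newcommand{\dl}{\delta}\newcommand{\ld}{\lambda}\newcommand{\Ld}{\Lambda}
\newcommand{\les}{\lesssim}\newcommand{\tO}{\widetilde O}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}\newcommand{\cR}{\mathcal R}\newcommand{\cV}{\mathcal V}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\sech}{sech}

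\begin{document}

\title[Soliton resolution for all times]{Soliton resolution for all times under the focusing $\Phi^4$-measure in the infinite volume limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q55, 37K10, 60H30}
\keywords{Gibbs measure; soliton resolution; infinite volume limit; nonlinear Schr\"odinger equation}

\begin{abstract}
On a long circle, a sample of the focusing $\Phi^4$-measure is a soliton plus small Gaussian fluctuations. Seong and Sosoe asked whether this fixed-time description has a dynamical counterpart under the cubic Schr\"odinger flow. We give one that holds on the whole time axis. Throughout the strongly nonlinear regime, with probability tending to one, the solution is for all times a soliton in uniform motion plus a superposition of linear waves with constant frequencies. The error is quadratic in the size of the waves, up to logarithms. The velocity of the soliton is Maxwellian, and the limiting white noise evolves by the free equation. At the critical scaling, where the radiation carries a positive fraction of the mass, we show that the soliton stays forever within a bounded distance of a straight line.
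\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Implications of the main results}

This paper concerns the motion of a typical sample of the focusing $\Phi^4$-measure
\begin{equation}\label{Gibbs}
d\rho_L=Z_L^{-1}e^{\frac{\sigma_L}4\int|\phi|^4-\frac12\int(|\partial_x\phi|^2+|\phi|^2)}\,\mathbf 1_{\{\|\phi\|_{2}^2\le DL\}}\prod_{x\in\T_L}d\phi(x),\qquad \sigma_L=\sigma L^{-\gamma},
\end{equation}
on $\T_L=\R/L\Z$, under the nonlinear Schr\"odinger equation
\begin{equation}\label{NLS0}
i\partial_t\phi+\partial_x^2\phi+\sigma_L|\phi|^2\phi=0 .
\end{equation}
The constants $\sigma,D>0$ and $0\le\gamma\le1$ are fixed and $L\to\infty$. The measure goes back to Lebowitz, Rose and Speer \cite{LRS}. Bourgain proved that \eqref{NLS0} is globally well-posed in $L^2$ \cite{B1} and preserves $\rho_L$ \cite{B2}.

The measure itself is by now well understood. For $\gamma<1$ almost all of the mass sits in one soliton \cite{R,TW}. For $\gamma=0$, Seong and Sosoe \cite{SS} showed that the rescaled remainder converges to white noise. For $\gamma=1$ and $\sigma$ above an explicit threshold $\sigma_*(D)$, a soliton coexists with a Gaussian background of comparable mass \cite{FOOT,FHT}.

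These works are motivated by soliton resolution, which is a statement about trajectories. Invariance transfers their conclusions to each fixed time, but it does not relate two different times. Seong and Sosoe ask for such a relation in \cite[\S1.5.5]{SS}. The results below have the following implications.

\begin{itemize}
\item[(i)] For every $\gamma<1$, a typical solution satisfies
\[
\text{solution}=\text{soliton in uniform motion}+\text{linear waves}+\text{smaller error}
\]
simultaneously for all $t\in\R$. This answers the question of \cite{SS} with no restriction on the time scale.
\item[(ii)] The velocity of the soliton has a Maxwell distribution, and the amplitudes of the waves have a Rayleigh--Jeans distribution.
\item[(iii)] The white noise of \cite{SS} evolves by the free Schr\"odinger equation.
\item[(iv)] For $\gamma=1$ and $\sigma>\sigma_*$ the soliton still follows a straight line for all times, although it crosses a macroscopic amount of radiation over and over again.
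\end{itemize}

\subsection{Main results}

We work in units in which the soliton is $Q(x)=\sech x$. Let $\ld$ be the larger root of $4\ld/\sigma_L+L/\ld=DL$; the two terms on the left are the masses of the soliton and of the radiation. Put
\[
\phi(t,x)=(2/\sigma_L)^{1/2}\ld\, u(\ld^2t,\ld x),\qquad \ell=\ld L,\qquad \eps=\sigma_L\ld^{-3},\qquad \dl_L=(\eps\ell)^{1/2},\qquad\Ld=\log\ell .
\]
Then $\ld\asymp L^{1-\gamma}$, $\dl_L^2\asymp L^{\gamma-1}$, and
\begin{equation}\label{NLS}
i\partial_tu+\partial_x^2u+2|u|^2u=0\quad\text{on }\T_\ell .
\end{equation}
The number $\eps$ is the temperature in these units. We identify $\T_\ell$ with $I=[-\ell/2,\ell/2]$ and write $T(x)=\tanh x$.

A wave acquires a phase when it crosses the soliton. The admissible wave numbers $k_n$, $n\in\Z$, are therefore given by
\[
k_n\ell-4\arctan k_n=2\pi n .
\]
With $\ell_n=\ell-4/(1+k_n^2)$, the radiation field with amplitudes $b=(b_n)$ is
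\begin{equation}\label{Rdef}
\cR[b](x)=\sum_{n\in\Z}\frac{b_ne^{ik_nx}(k_n+iT(x))^2+\overline{b_n}e^{-ik_nx}Q(x)^2}{\ell_n(1+k_n^2)} .
\end{equation}
Away from the soliton this is a sum of plane waves. We measure errors both in $L^2$ and mode by mode:
\[
\|h\|_X=\|h\|_{L^2(I)}+\sup_{\xi\in\frac{2\pi}\ell\Z}\Big|\int_Ih\,e^{-i\xi x}dx\Big| .
\]

\begin{theorem}\label{THM:1}
Let $0\le\gamma<1$ and let $\phi(0)$ have law $\rho_L$. There are a constant $C$ and functions $x_0,\theta_0,v,\omega,\Omega_n\in\R$ and $b_n\in\C$ of the initial datum such that, with probability tending to one,
\begin{equation}\label{main}
\sup_{t\in\R}\Big\|e^{-i(\theta_0+\omega t)}u(t,\cdot+x_0+vt)-Q-\cR\big[(b_ne^{-i\Omega_nt})_n\big]\Big\|_X\le\Ld^C\dl_L^2 ,
\end{equation}
and
\begin{equation}\label{disp}
|\omega-1|\le\Ld^C\eps^{1/2},\qquad|\Omega_n-(k_n^2-vk_n+\omega)|\le\Ld^C\jb{k_n}\dl_L/\ell\quad\text{for all }n .
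\end{equation}
Moreover, take a fixed number of distinct indices $n=n(L)$ for which $k_n$ stays bounded. Then
\[
x_0/\ell,\qquad\theta_0/2\pi,\qquad \eps^{-1/2}v,\qquad \dl_L^{-1}(1+k_n^2)^{1/2}b_n
\]
converge jointly in law to independent variables. The first two are uniform on $\R/\Z$, the third is a standard real Gaussian, and the others are standard complex Gaussians.
\end{theorem}

The radiation has $L^2$ norm of order $\dl_L$, so \eqref{main} determines it with relative error $\Ld^C\dl_L\to0$. In the original units the velocity $\ld v$ is asymptotically Gaussian with variance $4/(DL)$.

\begin{corollary}\label{COR}
Let $0\le\gamma<1$, and let $\xi$ be the complex white noise on $\R$ with formal density $e^{-\frac12\int|\xi|^2}$. For finitely many $t_j\in\R$ and $f_j\in C_c^\infty(\R)$, the variables $\ld\int\phi(t_j)\overline{f_j}$ converge jointly in law to $\int(e^{it_j\partial_x^2}\xi)\overline{f_j}$.
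\end{corollary}

For $\gamma=1$ we have $\dl_L\asymp1$, and the radiation is no longer small in $L^2$.

\begin{theorem}\label{THM:2}
Let $\gamma=1$ and $\sigma>\sigma_*(D)$. There are a constant $C$, independent of $L$, and functions $x_0,v$ of the initial datum such that, with probability tending to one,
\[
\inf_{t\in\R}\int_{|x-x_0-vt|\le C}|u(t,x)|^2dx\ge 1/C .
\]
Moreover, for every $\eta>0$,
\[
\inf_{t\in\R}\rho_L\Big(\|u(t)-e^{i\theta}Q(\cdot-x)\|_{L^\infty}\le\eta\ \text{ for some }\theta,x\text{ with }|x-x_0-vt|\le C\Big)\longrightarrow1 .
\]
\end{theorem}

\begin{remark}
Both theorems use the integrability of the cubic equation. Theorem \ref{THM:2} describes neither the phase of the soliton nor the evolution of the radiation. In particular, it does not construct a flow for the limiting states ``white noise plus Dirac mass'' of \cite[Remark 1.4]{FOOT}.
\end{remark}

\subsection{Related results}

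\begin{remark}\label{REM:static}
We use two known facts about $\rho_L$, stated here in our units.

(a) For $\gamma<1$, $\inf_{\theta,x}\|u(0)-e^{i\theta}Q(\cdot-x)\|_{L^2}\to0$ in probability. This is due to Tolomeo and Weber \cite[Theorems 1.1(i) and 1.3]{TW}, following Rider \cite{R} for $\gamma=0$.

(b) For $\gamma=1$ and $\sigma>\sigma_*$, one can couple $u(0)$ with a periodic Ornstein--Uhlenbeck field $O_L$ with fixed parameters so that
\[
\inf_{\theta,x}\|u(0)-L^{-1/2}O_L-e^{i\theta}Q(\cdot-x)\|_{H^1}\to0
\]
in probability. This is due to Forlano, H\"ofer and Tolomeo \cite[Theorems 1.3 and 1.6]{FHT}. The threshold and the mass of the soliton are given in \cite[Theorems 1.1 and 1.3]{FOOT}.

Like \cite{SS} and Chatterjee's statistical soliton resolution \cite{Ch}, these results do not relate the solution at different times.
\end{remark}

\begin{remark}
On a fixed circle, Kappeler and Topalov \cite{KT} constructed action-angle variables for \eqref{NLS}. Kappeler, Schaad and Topalov \cite{KST} approximated defocusing solutions by linear flows with corrected frequencies. Those results are not uniform in the length of the circle. Here about $\ell$ modes are excited, the Sobolev norm $H^{1/2}$ is infinite, and the soliton degenerates the spectral curve exponentially in $\ell$.
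\end{remark}

\subsection{Structure of the proof}

The proof has four steps. Only the first is probabilistic.

\textbf{Step 1 (Proposition \ref{PROP:static}).} For $\gamma<1$ the component of $u(0)$ transverse to the soliton is Gaussian up to an error $o(1)$ in total variation. In particular its $X$ norm is $O(\Ld\dl_L)$.

\textbf{Step 2 (Lemmas \ref{LEM:exp}--\ref{LEM:sol}).} Smallness in $X$ suffices to expand the monodromy matrix around that of the soliton, although the $L^1$ norm of the perturbation is large. The spectral curve has one small gap near each $k_n$ and one near each of $\pm i$. The Dirichlet data in these gaps encode the amplitudes $b_n$ and the position and phase of the soliton.

\textbf{Step 3 (Proposition \ref{PROP:lin}).} The Abel map evolves exactly linearly in time. We show that it is close to a diagonal map, with an error that depends on the current state and not on the elapsed time. A continuity argument then gives \eqref{main}. Adding the identities for two boundary conditions cancels the first-order error in the position and phase.

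\textbf{Step 4 (Proposition \ref{PROP:line}).} For $\gamma=1$ the gaps are not small. We replace the Abel map by a maximum principle, which shows that the logarithmic size of a Floquet solution is additive in $(x,t)$ up to a bounded error. Jensen's formula near the soliton eigenvalue then locates the soliton.

Section \ref{SEC:main} combines these steps.

\subsection{Comments on the literature}

\subsubsection{Solitons and radiation}
On the line, the soliton is orbitally stable in $L^2$ \cite{MP}, and soliton resolution holds for generic localized data \cite{BJM}. There the radiation escapes, whereas on a circle it returns indefinitely. For the Toda lattice in thermal equilibrium, Aggarwal \cite{A} proved a law of large numbers for the trajectories of quasiparticles.

\subsubsection{Integrable tools}
The Lax pair is due to Zakharov and Shabat \cite{ZS}. The motion of Dirichlet eigenvalues and its linearization by the Abel map go back to \cite{Du,IK,MT}; see \cite{GK} for the defocusing equation. The modes in \eqref{Rdef} are Kaup's squared eigenfunctions \cite{K}. What we add to these tools is a set of estimates that are uniform in $\ell$ and $t$.

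\section{Notations and preliminary lemmas}

\subsection{Notations}
The length $\ell$ is always large. We write $\tO(A)$ for a quantity bounded by $\Ld^CA$ with an absolute constant $C$, and $\jb{f,g}=\Re\int_If\bar g$. For sequences put
\[
|b|_X=\sup_n|b_n|+\Big(\ell^{-1}\sum_n|b_n|^2\Big)^{1/2}.
\]
Let $K(\xi)=\min(\ell,|\xi|^{-1})$, and let $\xi_n$ be real points with spacing $\gtrsim1/\ell$. Splitting the sum at $|\xi-\xi_n|=1$ gives
\begin{equation}\label{logsum}
\ell^{-1}\sum_n|b_n|K(\xi-\xi_n)\les\Ld|b|_X .
\end{equation}
If $f$ has supremum and total variation $O(1)$, then $|\int_Ife^{i\xi x}|\les K(\xi)$. Expanding $h$ in a Fourier series, we get
\begin{equation}\label{BV}
\sup_{\xi\in\R}\Big|\int_Ifh\,e^{-i\xi x}dx\Big|\les\Ld\|h\|_X .
\end{equation}
We also use the Plancherel--P\'olya inequality: if $F$ is entire of exponential type at most $\ell/2$, then
\begin{equation}\label{PP}
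\sum_n\sup_{|k-\xi_n|\le1/\ell}|F(k)|^2\les\ell\|F\|_{L^2(\R)}^2 .
\end{equation}
By duality, $\|\sum b_ne^{i\xi_nx}\|_{L^2(I)}^2\les\ell\sum|b_n|^2$.

\subsection{Normal modes}
Let $E(k)=e^{ik\ell/2}(k+i)/(k-i)$. The zeros of $E^2-1$ in $|\Im k|\le\frac12$ are the $k_n$, and $(E^2)'(k_n)=i\ell_n$. Define
\begin{gather*}
b_n(h)=\frac1{1+k_n^2}\int_Ie^{-ik_nx}\big[(k_n-iT)^2h-Q^2\bar h\big]dx,\\
\alpha(h)=\jb{\Im h,QT}+i\jb{\Re h,Q},\qquad\beta(h)=\jb{\Re h,xQ}+i\jb{\Im h,(xQ)'},\\
Ph=(\Re\alpha)\,ixQ+(\Im\alpha)\,(xQ)'+(\Re\beta)\,QT+(\Im\beta)\,iQ .
\end{gather*}
The four terms of $Ph$ change the velocity, width, position and phase of $Q$.

\begin{lemma}\label{LEM:modes}
We have $|b(h)|_X\les\Ld\|h\|_X$, $\|\cR[b]\|_X\les\Ld|b|_X$, and
\[
\|h-Ph-\cR[b(h)]\|_X\les e^{-c\ell}\|h\|_X .
\]
\end{lemma}

\begin{proof}
The first two bounds follow from \eqref{logsum}--\eqref{PP}. For the third it suffices to estimate the $L^2$ norm for smooth $h$ supported inside $I$. Use subscripts $1,2$ for values at $x_1,x_2$. Since $k_{-n}=-k_n$, we have $\cR[b(h)](x_1)=\sum_nf(k_n)/\ell_n$, where
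\begin{gather*}
f(k)=\int_Ie^{ik(x_1-x_2)}\frac{A\,h(x_2)+B\,\bar h(x_2)}{(k^2+1)^2}dx_2,\\
A=(k+iT_1)^2(k-iT_2)^2-Q_1^2Q_2^2,\qquad B=Q_1^2(k-iT_2)^2-(k+iT_1)^2Q_2^2 .
\end{gather*}
The residue theorem for $f/(E^2-1)$ gives
\[
2\pi\sum_n\frac{f(k_n)}{\ell_n}=\int_\R f+\int_{\R+i/2}\frac{fE^2}{1-E^2}+\int_{\R-i/2}\frac{fE^{-2}}{1-E^{-2}} .
\]
Take residues at $\pm i$ and use $1\pm T=e^{\pm x}Q$. This shows that $\frac1{2\pi}\int_\R f$ equals $h(x_1)$ plus the integrals of $h$ and $\bar h$ against the respective kernels
\[
Q_1Q_2\big[\tfrac12(x_1-x_2)(T_1-T_2)-1\big],\qquad \tfrac12Q_1Q_2(x_1-x_2)(T_1+T_2).
\]
Separating real and imaginary parts, we find $\frac1{2\pi}\int_\R f=(h-Ph)(x_1)$.

On $\R+i/2$ write $E^2/(1-E^2)=E^2+O(e^{-\ell})$. Since $|e^{ik(x_1-x_2)}|\le e^{\ell/2}$, the second part contributes $O(e^{-\ell/2})\|h\|_2$ in $L^2$ by Plancherel's theorem. In the first part, $E^2/(k^2+1)^2=e^{ik\ell}/(k-i)^4$. If $(A,B)$ is replaced by $((k-i)^4,0)$, the integral vanishes, because $x_1-x_2+\ell>0$. The differences $A-(k-i)^4$ and $B$ are sums of products, each containing a factor $1+T_1$ or $1-T_2$. These factors are multiplied by $|e^{ik(x_1-x_2+\ell)}|=e^{-(x_1+\ell/2)/2}e^{-(\ell/2-x_2)/2}$, and the result is $O(e^{-\ell/4})$. Plancherel's theorem applies again. The integral over $\R-i/2$ is symmetric.
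\end{proof}

\subsection{The Lax pair}
Let $u$ be a smooth solution of \eqref{NLS}, or more generally its image $e^{-i\omega t}u(t,x+vt)$ in a moving frame. With $\sigma_3=\diag(1,-1)$ and $\nu(k)=k^2-vk+\omega$, the equations
\begin{gather*}
\partial_x\psi=\big(\tfrac{ik}2\sigma_3+U_u\big)\psi,\qquad\partial_t\psi=V\psi,\\
U_u=\begin{pmatrix}0&u\\-\bar u&0\end{pmatrix},\qquad V=-\tfrac i2\nu\sigma_3+(v-k)U_u+i\begin{pmatrix}|u|^2&u_x\\\bar u_x&-|u|^2\end{pmatrix}
\end{gather*}
are compatible. Their transfer matrices have determinant one, are entire in $k$, and are unitary for real $k$. Let $M_J$ be the transfer matrix across an interval $J$, and $M$ the one across a period. Write
\[
M=\Delta+N,\quad N=\begin{pmatrix}a&M_{12}\\M_{21}&-a\end{pmatrix},\quad\chi_\pm=a\pm\tfrac12(M_{12}-M_{21}),\quad d=\tfrac12(M_{12}+M_{21}).
\]
We have $\partial_tM=[V,M]$, with $V$ evaluated at the base point, so $\Delta=\frac12\tr M$ is conserved. In the basis $e_\pm=(1,\pm1)^T$, the matrix $N$ is $\left(\begin{smallmatrix}d&\chi_-\\\chi_+&-d\end{smallmatrix}\right)$. Thus $\chi_\pm=0$ exactly when $e_\pm$ is an eigenvector of $M$, and the eigenvalue is then $\Delta\pm d$. The eigenvalues $\pm y$ of $N$ satisfy
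\[
y^2=\Delta^2-1=a^2+M_{12}M_{21}=d^2+\chi_+\chi_- .
\]
Let $\mathcal C_j$ be the circle $|k|=(2j+1)\pi/\ell$.

\begin{lemma}\label{LEM:asy}
Fix a smooth solution. On $\mathcal C_j$, as $j\to\infty$, there is a choice of $y$ such that $|y|\asymp e^{\ell|\Im k|/2}$ and, locally uniformly in $(x,t)$,
\[
N/y=\sigma_3+O(|k|^{-1}),\qquad V=-\tfrac i2\nu\,N/y+O(|k|^{-1}).
\]
\end{lemma}

\begin{proof}
One integration by parts in Duhamel's formula gives the standard estimate
\[
M_J=e^{ik|J|\sigma_3/2}+O(e^{|J||\Im k|/2}/|k|).
\]
This proves the claims about $y$ and $\hat N=N/y$. Next, $\partial_tM$ is the integral of $U_{u_t}$ between two transfer matrices. As $U_{u_t}$ is off-diagonal, the same estimate and another integration by parts give $\partial_tM=O(|y/k|)$. Hence $[V,\hat N]=O(1/|k|)$.

Since $\hat N^2=1$ and both matrices are traceless, $V=z\hat N+\frac12\hat N[\hat N,V]$ with $z=\frac12\tr(V\hat N)$, and the two summands anticommute. Therefore
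\[
z^2=-\det V+O(|k|^{-2})=-\nu^2/4+O(|k|).
\]
Together with $z\sim-\frac i2k^2$, this gives $z=-\frac i2\nu+O(1/|k|)$.
\end{proof}

\section{Reduction to a Gaussian field near the soliton manifold}

In this section $\gamma<1$. Let $q=\sum_jQ(\cdot+j\ell)$, which is smooth on $\T_\ell$ and differs from $Q$ by $O(e^{-c\ell})$. Put
\[
\cV=\{h:\jb{h,q}=\jb{h,iq}=\jb{h,q'}=0\},\qquad\cA(h)=\|h\|_{H^1}^2-\int q^2\big(6(\Re h)^2+2(\Im h)^2\big).
\]
On the line, $\cA(h)\ge c_0\|h\|_{H^1}^2$ under these orthogonality conditions \cite{W}. A partition of unity at scale $\ell$ gives the same bound on $\cV$, uniformly in large $\ell$. Let $G$ be the Gaussian field on $\cV$ with formal density $e^{-\cA/\eps}$.

\begin{lemma}\label{LEM:G}
The covariance of $G$ is at most $C\eps(1-\partial_x^2)^{-1}$. Moreover, $\|G\|_2^2=\eps\ell/2+O(\eps\ell^{1/2})$ in mean square, and
\begin{equation}\label{cov}
\E\jb{G,f}\jb{G,g}=\tfrac\eps2\jb{(1-\partial_x^2)^{-1}f,g}+O(\eps\|f\|_\infty\|g\|_2).
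\end{equation}
\end{lemma}

\begin{proof}
Let $B=(1-\partial_x^2)^{-1/2}$ and $\mathcal K=B\diag(6q^2,2q^2)B$, acting on real and imaginary parts. Let $1-\Pi$ be the orthogonal projection onto the span of $Bq,Biq,Bq'$. The covariance is $\frac\eps2BSB$, where $S$ is the inverse of $\Pi(1-\mathcal K)\Pi$ on the range of $\Pi$, extended by zero. Coercivity gives $\|S\|\les1$. The operator $S-1=S\mathcal K\Pi-(1-\Pi)$ has trace norm $O(1)$, and it maps $L^\infty$ to $L^2$ with norm $O(1)$. This gives \eqref{cov} and $\E\|G\|_2^2=\eps\ell/2+O(\eps)$. Finally, $\operatorname{Var}\|G\|_2^2\les\eps^2\tr B^4\les\eps^2\ell$.
\end{proof}

\begin{proposition}\label{PROP:static}
On an event of probability tending to one,
\begin{equation}\label{coord}
u(0)=e^{i\theta_0}\big((1+a)q+h\big)(\cdot-x_0),\qquad a\in\R,\quad h\in\cV .
\end{equation}
Conditionally on this event, $(\theta_0,x_0)$ is uniform and independent of $(a,h)$, $a=O(\eps^{1/2}\dl_L)$ in probability, and the total variation distance between $h$ and $G$ tends to zero.
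\end{proposition}

\begin{proof}
By the choice of $\ld$, the mass cutoff reads $s:=2+\eps\ell/2-\|u\|_2^2\ge0$. The formal density of $u(0)$ is
\[
\exp\big(-[\mathcal S(u)+(1-\ld^{-2})s]/\eps\big),\qquad \mathcal S(u)=\|u\|_{H^1}^2-\|u\|_4^4 .
\]
Fix a small $r>0$. By the implicit function theorem, $(\theta_0,x_0,s,h)$ with $0\le s\le r$ and $\|h\|_2\le r$ are coordinates. Here $a$ is determined by $(1+a)^2\|q\|_2^2=2+\eps\ell/2-s-\|h\|_2^2$, so that
\begin{equation}\label{abound}
|a|\les s+\big|\|h\|_2^2-\eps\ell/2\big|+e^{-c\ell}.
\end{equation}
By Remark \ref{REM:static}(a), these coordinates cover a set of probability tending to one.

We change variables as in \cite{SS}, by applying the area formula to the conditions $\jb{\cdot,iq}=\jb{\cdot,q'}=0$ along each orbit of translations and phase rotations. The Jacobian is a $2\times2$ determinant whose entries pair $(1+a)q+h$ with $q$, $iq'$ and $q''$. We also replace $a$ by $s$. It follows that $(\theta_0,x_0)$ is uniform and independent of $(s,h)$. With respect to $ds\otimes\operatorname{Law}(G)$, the pair $(s,h)$ has density proportional to
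\[
\mathcal J\,e^{-[F(h,s)+(1-\ld^{-2})s]/\eps},\qquad\mathcal J=1+O(|a|+\|h\|_2),
\]
where $F=\mathcal S((1+a)q+h)-\mathcal S(q)-\cA(h)$. The infinite kinetic energies cancel in $F$. Since $q''-q+2q^3=O(e^{-c\ell})$, expanding gives
\begin{equation}\label{Fbound}
|F|\les a^2+|a||\jb{h,q^3}|+\int q|h|^3+\int|h|^4+e^{-c\ell}.
\end{equation}
By Lemma \ref{LEM:G}, $F(G,\eps s')/\eps\to0$ and $\mathcal J\to1$ in probability, for each fixed $s'\ge0$.

We claim that, for $0\le s\le r$,
\begin{equation}\label{Zs}
\log\E\big[e^{-F(G,s)/\eps}\mathbf 1_{\{\|G\|_2\le r\}}\big]\le C(s^2+s\eps^{1/2})/\eps+C\dl_L .
\end{equation}
Talagrand's inequality \cite{T,FU} states that a law with relative entropy $H$ with respect to $G$ is the law of some $G+Y$ with $\E\cA(Y)/\eps\le H$. By the Gibbs variational principle, the left side of \eqref{Zs} is therefore at most
\[
\eps^{-1}\E\sup\big\{|F(G+Y,s)|-c_0\|Y\|_{H^1}^2:\ Y\in\cV\cap H^1,\ \|G+Y\|_2\le r\big\}.
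\]

Suppose first that $\|G\|_2\le r$, so that $\|Y\|_2\le2r$. Let $Z=s+|\|G\|_2^2-\eps\ell/2|+e^{-c\ell}$. Then \eqref{abound} gives $|a|\les Z+\|G\|_2\|Y\|_2+\|Y\|_2^2$. Also $\int(|Y|^3+|Y|^4)\les r\|Y\|_{H^1}^2$. For small $r$, \eqref{Fbound} and Young's inequality bound the supremum by a constant times
\[
Z^2+Z|\jb{G,q^3}|+\|G\|_2^2\jb{G,q^3}^2+\int q|G|^3+\int|G|^4+e^{-c\ell}.
\]
The expectation of this is $O(s^2+s\eps^{1/2}+\eps\dl_L)$.

If $\|G\|_2>r$, then $\|Y\|_2\le2\|G\|_2$. Since $\|Y\|_4^4\les\|Y\|_2^3\|Y\|_{H^1}$, the supremum is $O(1+\|G\|_4^4+\|G\|_2^6)$. This event has probability smaller than any power of $\dl_L$, so its contribution is negligible. This proves \eqref{Zs}.

Put $s=\eps s'$ and consider $e^{-F/\eps+\ld^{-2}s'}\mathbf 1_{\{s\le r,\|G\|_2\le r\}}$ under the probability measure $e^{-s'}ds'\otimes\operatorname{Law}(G)$. It tends to $1$ in probability. The right side of \eqref{Zs} is at most $s'/2+o(1)$ and tends to zero for fixed $s'$. By dominated convergence, the integral has upper limit at most $1$. Hence the convergence holds in $L^1$. The bounded factor $\mathcal J$ does not affect this. So $(s/\eps,h)$ is close in total variation to an exponential variable and an independent copy of $G$. The bound on $a$ follows from \eqref{abound}.
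\end{proof}

\section{The spectral problem near a soliton}\label{SEC:spec}

In this section the potential is $Q+h$, $M=M_I$, and
\begin{equation}\label{small}
\|h\|_X\le\Ld^3\dl,\qquad e^{-\sqrt\ell}\le\dl\le\Ld^{-C_0}.
\end{equation}
The absolute constant $C_0$ is chosen last, so that every quantity $\tO(\dl)$ below is small. Let
\[
\D=\{|k-i|\le\tfrac12\},\qquad\D_n=\{|k-k_n|\le1/\ell\}.
\]

\subsection{Expansion of the transfer matrix}
For $h=0$, a fundamental matrix is
\begin{equation}\label{Psi}
\Psi(x,k)=\begin{pmatrix}k+iT&iQ\\iQ&k-iT\end{pmatrix}e^{ikx\sigma_3/2},\qquad\det\Psi=k^2+1 .
\end{equation}
For $J\subset I$ write $M_J=M_J^0+M_J^1+M_J^2$. Here $M_J^0$ corresponds to $h=0$, $M_J^1$ is the term linear in $h$, and $M_J^2$ is the remainder.

\begin{lemma}\label{LEM:exp}
For $j=1,2$ we have $\|M_J^j\|_{L^2(\R)}=\tO(\dl^j)$, and $M_J^j(k)=\tO(\dl^je^{|J||\Im k|/2})$ for all $k\in\C$.
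\end{lemma}

\begin{proof}
Each $M_J^j$ is $O(e^{|J||\Im k|/2})$ with some constant. By the Phragm\'en--Lindel\"of principle, it suffices to treat real $k$. Then $\Psi$ is a multiple of a unitary matrix. For $J=[x_1,x_2]$,
\[
M_J=\Psi(x_2)\Phi(x_2)\Psi(x_1)^{-1},\qquad\Phi'=W\Phi,\quad\Phi(x_1)=1,\quad W=\mathbf 1_J\Psi^{-1}U_h\Psi .
\]
On $J$,
\begin{equation}\label{W}
W_{12}=-\overline{W_{21}}=e^{-ikx}\frac{(k-iT)^2h-Q^2\bar h}{k^2+1},\qquad|W_{11}|=|W_{22}|\les\frac{Q|h|}{\jb k}.
\end{equation}
By \eqref{BV}, there is an even function $H$, independent of $k$, with $\|H\|_{L^2\cap L^\infty}=\tO(\dl)$ and $|\widehat W_{12}(\xi)|\le H(\xi+k)$. Also $\|\widehat W_{11}\|_{L^2\cap L^\infty}=\tO(\dl/\jb k)$. Thus $|\int W|\les H(k)+\tO(\dl/\jb k)$, which proves the case $j=1$.

Let $\mathbb A$ be the algebra of Fourier transforms of finite measures on $\R$. On $J$, the primitive of a function $f$ supported in $J$ equals $f*\mathbf 1_{[0,\ell]}$, and
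\[
\|f*\mathbf 1_{[0,\ell]}\|_{\mathbb A}\les\int|\hat f|K\les\Ld\|\hat f\|_{L^2\cap L^\infty}.
\]
Multiplication by $\mathbb A$ is bounded for the last norm. So the equation $\Phi=1+(W\Phi)*\mathbf 1_{[0,\ell]}$ is a contraction in $\mathbb A$, with constant $\tO(\dl)$. Consequently $\Phi-1$ and $W^\sharp(x)=\int_x^{x_2}W$ agree on $J$ with functions of $\mathbb A$-norm $O(m(k))$, where
\[
m=H*K+\Ld^C\dl/\jb k .
\]
Split $K$ at $|\xi|=1$ into a part with $L^1$ norm $O(\Ld)$ and a part bounded in $L^{4/3}\cap L^2$. Young's inequality gives
\[
\|m\|_{L^4\cap L^\infty}=\tO(\dl),\qquad\|H^2*K\|_{L^2\cap L^\infty}=\tO(\dl^2).
\]
By Fubini's theorem,
\[
\Phi(x_2)-1-\int W=\int W^\sharp W+\int W^\sharp W(\Phi-1).
\]
The last term is $O(m^2)$. By Plancherel's theorem, the first term on the right is $O(H^2*K+m^2)$. This proves the case $j=2$.
\end{proof}

Outside $\D$ and its complex conjugate, \eqref{Psi} gives
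\begin{equation}\label{M0}
M^0=\diag(E,1/E)+O\big(e^{-\ell/2}\jb k^{-1}e^{\ell|\Im k|/2}\big).
\end{equation}
Put $y_0=(E-1/E)/2$. Near the real axis, $y_0=-i\sin(k\ell/2-2\arctan k)$. Hence $|y_0|\asymp\ell|k-k_n|$ in $\D_n$, and $|y_0|\gtrsim e^{\ell|\Im k|/2}$ outside all the discs. Write $y_n'=y_0'(k_n)$, so that $|y_n'|=\ell_n/2$.

\subsection{The spectrum near the real axis}
Let $\eta_n=\sup_{\D_n}|M-\diag(E,1/E)|$. By Lemma \ref{LEM:exp}, \eqref{PP}, \eqref{W} and \eqref{M0},
\begin{equation}\label{eta}
|\eta|_X=\tO(\dl),\qquad\big|\big(M_{12}(k_n)-b_n(h)\big)_n\big|_X=\tO(\dl^2).
\end{equation}

\begin{lemma}\label{LEM:real}
The functions $\Delta^2-1$ and $\chi_\pm$ have no zeros outside $\D$, its conjugate, and the $\D_n$. In $\D_n$, the function $\Delta^2-1$ has two zeros $\tau_n\pm g_n$, and $\chi_\pm$ has one zero $\mu_n^\pm$. They all lie within $O(\eta_n/\ell)$ of $k_n$.

Write $\Delta^2-1=((k-\tau_n)^2-g_n^2)Y_n^2$ in $\D_n$, with $Y_n(k_n)/y_n'$ close to $1$, and put $p_n^\pm=\pm(d/Y_n)(\mu_n^\pm)$. Then
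\begin{equation}\label{mup}
\begin{split}
y_n'\,(\mu_n^\pm-\tau_n)&=\mp\tfrac12(M_{12}-M_{21})(k_n)+O(\eta_n^2),\\
y_n'\,p_n^\pm&=\pm\tfrac12(M_{12}+M_{21})(k_n)+O(\eta_n^2).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Outside the discs, $\chi_\pm/y_0$ and $(\Delta^2-1)/y_0^2$ are $1+\tO(\dl)$. Rouch\'e's theorem gives the numbers of zeros. In $\D_n$ we have $a=y_0+O(\eta_n)$ and $M_{12},M_{21}=O(\eta_n)$. So $|y_0|\les\eta_n$ at each zero, and also at the unique zero $k_n^*$ of $a$. By the argument principle,
\[
2\tau_n-2k_n^*=-\frac1{2\pi i}\oint_{\partial\D_n}\log\big(1+M_{12}M_{21}/a^2\big)dk=O(\eta_n^2/\ell).
\]
On $\partial\D_n$ we have $Y_n=(1+O(\eta_n))y_0/(k-k_n)$, and the maximum principle extends this to $\D_n$. For $|k-k_n|\les\eta_n/\ell$, Cauchy's estimates now show that $a'$ and $Y_n$ equal $y_n'(1+O(\eta_n))$, and that $M_{12},M_{21}$ vary by $O(\eta_n^2)$. Inserting this into $\chi_\pm(\mu_n^\pm)=0$ and the definition of $p_n^\pm$ gives \eqref{mup}.
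\end{proof}

\subsection{The spectrum of the soliton}

\begin{lemma}\label{LEM:sol}
In $\D$, the function $\Delta^2-1$ has two zeros $\tau\pm g$, and $\chi_\pm$ has one zero $\mu^\pm$. They satisfy $|g|+|\mu^\pm-\tau|\les e^{-c\ell}$. If $M(\mu^\pm)e_\pm=\zeta^\pm e_\pm$, then
\begin{equation}\label{tauzeta}
\tau=i+\alpha(h)+\tO(\dl^2),\qquad\zeta^+\zeta^-=-\exp\big(2\beta(h)+\tO(\dl^2)\big).
\end{equation}
The first error is also $O(\|h\|^2_{L^1(-\Ld^2,\Ld^2)}+e^{-c\Ld^2})$.
\end{lemma}

\begin{proof}
By Lemma \ref{LEM:exp}, \eqref{M0} and the maximum principle, both $2e^{ik\ell/2}\Delta$ and $-2e^{ik\ell/2}\chi_\pm$ equal $(k-i)/(k+i)+\tO(\dl)$ in $\D$. So each of $\Delta-1$, $\Delta+1$, $\chi_+$, $\chi_-$ has one zero, at distance $\tO(\dl)$ from $i$. Since $e^{ik\ell/2}\Delta$ is bi-Lipschitz near $i$, all points of $\D$ where $\Delta=O(1)$ are exponentially close to one another.

Put $A_-=e^{ik\ell/4}M_{[-\ell/2,0]}$ and $A_+=e^{ik\ell/4}M_{[0,\ell/2]}^{-1}$. Lemma \ref{LEM:exp} applies to both, since the inverse is the adjugate. Let $f_-=A_-e_2$ and $f_+=A_+e_1$, where $e_1,e_2$ is the standard basis. For $h=0$ and $k\in\D$, up to $O(e^{-c\ell})$,
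\begin{equation}\label{Jost}
f_-=\frac{(i,k)^T}{k+i},\qquad f_+=\frac{(k,i)^T}{k+i},\qquad A_-e_1=A_+e_2=0 .
\end{equation}
For general $h$ these identities hold up to $\tO(\dl)$. As $\det A_\pm=O(e^{-c\ell})$, there are holomorphic functions $r_\pm=\tO(\dl)$ with
\begin{equation}\label{rank}
A_-e_1=r_-f_-+O(e^{-c\ell}),\qquad A_+e_2=r_+f_++O(e^{-c\ell}).
\end{equation}
At $\mu^\pm$ we have $A_-e_\pm=\zeta^\pm A_+e_\pm$, so $|\zeta^\pm|\asymp1$. Then $\Delta(\mu^\pm)=O(1)$, and hence $\mu^\pm=\tau+O(e^{-c\ell})$. It follows that $f_-(\tau)=\Gamma f_+(\tau)+O(e^{-c\ell})$ for some $\Gamma=1+\tO(\dl)$, and
\[
\zeta^\pm=\pm\Gamma\,\frac{1\pm r_-(\tau)}{1\pm r_+(\tau)}+O(e^{-c\ell}),\qquad\zeta^+\zeta^-=-\Gamma^2(1+\tO(\dl^2)).
\]

It remains to expand $\tau$ and $\Gamma$. At $k=i$ the two columns of $\Psi/(k+i)$ coincide. Call their common value $f$, and let $\dot f$ be the $k$-derivative of the second column minus the first. Both solve the unperturbed equation at $k=i$, and
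\[
f=\tfrac Q2(e^{x/2},e^{-x/2})^T,\qquad2i\dot f=2xf+(-e^{-x/2},e^{x/2})^T,\qquad\det(f,\dot f)=\tfrac1{2i}.
\]
Let $M^0(0,x)$ be the unperturbed transfer matrix from $x$ to $0$ at $k=i$. Expanding $f_-(\tau)-\Gamma f_+(\tau)$ by Lemma \ref{LEM:exp} gives
\[
(\tau-i)\dot f(0)-(\Gamma-1)f(0)+\int_IM^0(0,x)U_hf\,dx=\tO(\dl^2).
\]
Take determinants with $f(0)$ and with $\dot f(0)$. Up to $\tO(\dl^2)$,
\begin{align*}
\tau-i&=2i\int\det(U_hf,f)=i\int(Q\Re h-iQT\Im h)=\alpha(h),\\
\Gamma-1&=2i\int\det(U_hf,\dot f)=\int\big(x(Q\Re h-iQT\Im h)+iQ\Im h\big)=\beta(h).
\end{align*}
This proves \eqref{tauzeta}.

For the last claim, define $A_\pm^R$ and $f_\pm^R$ with $R=\Ld^2$ in place of $\ell/2$. Lemma \ref{LEM:exp} on the two outer intervals gives $f_-=A_-^R(e_2+o(1))$ and $f_+=A_+^R(e_1+o(1))$. By \eqref{rank} for $A_\pm^R$, the vector $f_\pm$ is a scalar multiple of $f_\pm^R$ up to $O(e^{-cR})$, with a factor close to $1$. Hence $f_-^R(\tau)=\Gamma'f_+^R(\tau)+O(e^{-cR})$ for some $\Gamma'$. Let $r=\|h\|_{L^1(-R,R)}$. By Gronwall's inequality, the linear term of $A_\pm^R$ is $O(r)$ and the remainder is $O(r^2)$. So \eqref{Jost} gives $|\tau-i|+|\Gamma'-1|\les r+e^{-cR}$, and the expansion above has error $O(r^2+e^{-cR})$.
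\end{proof}

The symmetry $(\psi_1,\psi_2,k)\mapsto(\bar\psi_2,-\bar\psi_1,\bar k)$ gives the corresponding description of the zeros near $-i$, with $\chi_+$ and $\chi_-$ exchanged. It also shows that $\tau_n$ and $g_n^2$ are real.

\section{Linearization of the flow for all times}

The goal of this section is the following deterministic statement.

\begin{proposition}\label{PROP:lin}
There are absolute constants $C_0,\ell_0$ with the following property. Let $\ell\ge\ell_0$ and $e^{-\sqrt\ell}\le\dl\le\Ld^{-C_0}$. Let $u$ solve \eqref{NLS} with $u(0)=Q+h_0$ and $\|h_0\|_X<\dl$. Then there are real numbers $v,\omega,\Omega_n$ such that
\[
\sup_{t\in\R}\Big\|e^{-i\omega t}u(t,\cdot+vt)-Q-Ph_0-\cR\big[(b_n(h_0)e^{-i\Omega_nt})_n\big]\Big\|_X=\tO(\dl^2).
\]
With $\tau$ as in Lemma \ref{LEM:sol}, they satisfy
\begin{equation}\label{freq}
v=2\Re\tau+\tO(\dl^2/\ell),\quad\omega=|\tau|^2+\tO(\dl^2/\ell),\quad\Omega_n=k_n^2-vk_n+\omega+\tO(\jb{k_n}\dl/\ell).
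\end{equation}
\end{proposition}

Until the end of its proof we assume that $u$ is smooth.

\subsection{Normalized differentials}
Add to $\Z$ two indices $\star$ and $\bar\star$, for the gaps near $i$ and $-i$. Thus $\tau_\star=\tau$ and $\tau_{\bar\star}=\bar\tau$. Let $\D_\star,\D_{\bar\star}$ be the discs of radius $1/\ell$ around these points. For every index $m$ put
\[
w_m(k)=\sqrt{(k-\tau_m)^2-g_m^2},\qquad\jb f_m=\frac1{2\pi i}\oint_{\partial\D_m}\frac{f\,dk}{w_m}=\frac1\pi\int_0^\pi f(\tau_m+g_m\cos\theta)d\theta .
\]
Here $f$ is holomorphic in $\D_m$, the root is cut along the segment $[\tau_m-g_m,\tau_m+g_m]$, and $w_m\sim k$ at infinity. Off these segments, let $y$ be the branch of $\sqrt{\Delta^2-1}$ close to $y_0$. In $\D_m$ we have $y=Y_mw_m$, with $Y_m$ holomorphic and nonzero. All these objects are conserved by the flow.

\begin{lemma}\label{LEM:diff}
For each $n\in\Z\cup\{\star\}$ there is a function $\varrho_n$, holomorphic off the segments, with the following properties.
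\begin{itemize}
\item[(i)] $k\varrho_n\to1$ uniformly on $\mathcal C_j$ as $j\to\infty$.
\item[(ii)] The function $f_{nm}=w_m\varrho_n$ is holomorphic in $\D_m$. We have $\jb{f_{nn}}_n=1$ and $|f_{nn}|\les1$. For $m\ne n$ we have $\jb{f_{nm}}_m=0$ and $|f_{nm}|\les(\ell|\tau_m-\tau_n|)^{-1}$.
\item[(iii)] For each real polynomial $\nu$ of degree at most two with coefficients $O(1)$,
\[
[\nu]_n:=\lim_j\frac1{2\pi i}\oint_{\mathcal C_j}\nu\varrho_n\,dk=\nu(\tau_n)+\tO(\jb{\tau_n}\dl^2/\ell).
\]
This number is real if $n\in\Z$.
\end{itemize}
\end{lemma}

\begin{proof}
For points $s_m$ with $|s_m-\tau_m|\le|g_m|$, set
\[
\varrho_n=\frac1{w_n}\prod_{m\ne n}\frac{k-s_m}{w_m}.
\]
Outside $\D_m$, the $m$th factor is $1+O(|g_m|/|k-\tau_m|)$. Since $(g_m)$ is square summable, the product converges and (i) holds. Recall that $|g_m|\les\eta_m/\ell$ for $m\in\Z$. By \eqref{logsum} and \eqref{eta}, we have $f_{nn}=1+\tO(\dl)$ in $\D_n$, and for $m\neq n$,
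\[
f_{nm}=(k-s_m)\varphi_m,\qquad\varphi_m=\frac{1+\tO(\dl)}{k-\tau_n}\quad\text{in }\D_m .
\]
On the $m$th segment, $\varphi_m$ is constant up to a factor $1+\tO(\dl)$. Therefore
\[
(s_m)\longmapsto\big(\jb{k\varphi_m}_m/\jb{\varphi_m}_m\big)
\]
maps the product of the discs $|s_m-\tau_m|\le|g_m|$ into itself. It is continuous in the product topology by dominated convergence, so the Schauder--Tychonoff theorem gives a fixed point. For $n\in\Z$ the map preserves the convex set where $s_m\in\R$ for $m\in\Z$ and $s_{\bar\star}=\overline{s_\star}$. We take the fixed point in that set, so that $\varrho_n(\bar k)=\overline{\varrho_n(k)}$.

At the fixed point, $\jb{f_{nm}}_m=0$ for $m\ne n$. Cauchy's theorem and (i) then give $\jb{f_{nn}}_n=1$, and
\[
[\nu]_n-\nu(\tau_n)=\sum_m\big\langle(\nu-\nu(\tau_m))f_{nm}\big\rangle_m .
\]
A term with $m\ne n$ is $O(|g_m|^2(1+\jb{\tau_n}/|\tau_m-\tau_n|))$. The term $m=n$ is $O(\jb{\tau_n}\ell|g_n|^2)$, because $\jb{k-\tau_n}_n=0$. Summing by \eqref{logsum} and \eqref{eta} proves (iii).
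\end{proof}

We now choose the moving frame. Since $[k]_\star$ is close to $i$, there are unique real $v,\omega$ for which $\nu(k)=k^2-vk+\omega$ satisfies
\begin{equation}\label{frame}
[\nu]_\star=0 .
\end{equation}
Put $\Omega_n=[\nu]_n$. Then \eqref{freq} follows from Lemmas \ref{LEM:diff}(iii) and \ref{LEM:real}.

\subsection{Motion of the Dirichlet data}
Let $h(t)=e^{-i\omega t}u(t,\cdot+vt)-Q$, and consider a time interval containing $0$ on which \eqref{small} holds. For every index $m$, let $\mu_m$ be the zero of $\chi_+$ in $\D_m$, and put
\[
p_m=(d/Y_m)(\mu_m),\qquad z_m=\mu_m-\tau_m+p_m,\qquad z_m^*=\mu_m-\tau_m-p_m .
\]
Then $z_mz_m^*=g_m^2$. The size $r_m=\ell(|z_m|+|z_m^*|)$ is $O(\eta_m)$ for $m\in\Z$, and is exponentially small for $m=\star,\bar\star$.

Let $V_+$ be the lower left entry of $V$ in the basis $e_\pm$. At a zero of $\chi_+$, the equation $\partial_tN=[V,N]$ gives $\partial_t\chi_+=2V_+d$ and $\partial_td=-V_+\chi_-$. With $\kappa_m=-2(V_+Y_m/\chi_+')(\mu_m)$, this yields
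\begin{equation}\label{Dub}
\dot\mu_m=\kappa_mp_m,\qquad\frac d{dt}\,d(\mu_m)=\kappa_m\frac{(\Delta^2-1)'}{2Y_m}(\mu_m).
\end{equation}
Insert $d(\mu_m)=p_mY_m(\mu_m)$ and $\Delta^2-1=w_m^2Y_m^2$. We find $\dot p_m=\kappa_m(\mu_m-\tau_m)$, and so
\begin{equation}\label{zdot}
\dot z_m=\kappa_mz_m,\qquad\dot z_m^*=-\kappa_mz_m^* .
\end{equation}
This also holds when $g_m=0$.

For $f$ holomorphic in $\D_m$, expand $f(\tau_m+\frac12(z+z^*))=\sum c_{jj'}z^j(z^*)^{j'}$ and put
\[
F_m[f]=\sum_{j\ne j'}\frac{c_{jj'}}{j-j'}z_m^j(z_m^*)^{j'}.
\]
The omitted diagonal terms add up to $\jb f_m$. Hence \eqref{zdot} and Cauchy's estimates give
\begin{equation}\label{Fm}
\kappa_mf(\mu_m)=\kappa_m\jb f_m+\frac d{dt}F_m[f],\qquad F_m[f]=f'(\tau_m)p_m+O\big(r_m^2\sup_{\D_m}|f|\big).
\end{equation}
In particular, $|F_m[f]|\les r_m\sup_{\D_m}|f|$.

\begin{lemma}\label{LEM:Abel}
Let $\mathcal F_n=\sum_mF_m[f_{nm}]$. Then $\mathcal F_n=\tO(\dl)$, and
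\[
\int_0^t\kappa_n\,dt'=i[\nu]_nt-\mathcal F_n(t)+\mathcal F_n(0).
\]
\end{lemma}

\begin{proof}
The bound follows from Lemma \ref{LEM:diff}(ii), \eqref{logsum} and \eqref{eta}. The function $y\varrho_n$ is entire, since it equals $Y_mf_{nm}$ in $\D_m$. The $\mu_m$ are all the zeros of $\chi_+$, and they are simple. So
\[
\sum_{\mu_m\text{ inside }\mathcal C_j}\kappa_mf_{nm}(\mu_m)=-\frac1{2\pi i}\oint_{\mathcal C_j}\frac{2V_+y}{\chi_+}\varrho_n\,dk .
\]
By Lemma \ref{LEM:asy}, $-2V_+y/\chi_+=i\nu+O(1/|k|)$ on $\mathcal C_j$. The right side therefore tends to $i[\nu]_n$, locally uniformly in time. Apply \eqref{Fm} on the left, integrate in time, and let $j\to\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{PROP:lin}}
We remain on a time interval on which \eqref{small} holds.

We begin with the radiation. By \eqref{zdot} and Lemma \ref{LEM:Abel},
\[
z_n^*(t)=z_n^*(0)e^{-i\Omega_nt}(1+\tO(\dl)).
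\]
By \eqref{mup}, $-y_n'z_n^*=M_{12}(k_n)+O(\eta_n^2)$. Since $\Omega_n$ is real, \eqref{eta} gives
\begin{equation}\label{bt}
\big|\big(b_n(h(t))-e^{-i\Omega_nt}b_n(h_0)\big)_n\big|_X=\tO(\dl^2).
\end{equation}

Next we treat the soliton. Since $\tau$ is conserved, \eqref{tauzeta} gives $\alpha(h(t))=\alpha(h_0)+\tO(\dl^2)$. We have $\zeta^+=(\Delta+d)(\mu_\star)$, so \eqref{Dub} implies
\[
\frac d{dt}\log\zeta^+=\kappa_\star\,(\Delta'/Y_\star)(\mu_\star).
\]
On $\partial\D_\star$ we have $|y|\asymp|\Delta|$, $|\Delta'/\Delta|\les\ell$ and $|w_\star|\asymp1/\ell$. Thus $\Delta'/Y_\star=O(1)$ in $\D_\star$. By \eqref{Fm}, Lemma \ref{LEM:Abel} and \eqref{frame},
\begin{equation}\label{zetat}
\log\frac{\zeta^+(t)}{\zeta^+(0)}=-\jb{\Delta'/Y_\star}_\star\big(\mathcal F_\star(t)-\mathcal F_\star(0)\big)+O(e^{-c\ell}).
\end{equation}

Replacing $u$ by $-u$ conjugates the Lax pair by $\sigma_3$. This preserves $\Delta$ and exchanges $e_+$ with $e_-$. Hence \eqref{zetat} also holds for $\zeta^-$, with a sum $\mathcal F_\star^-$ built from the zeros of $\chi_-$ and the same functions $f_{\star m}$. By \eqref{mup}, $p_m^++p_m^-=O(\eta_m^2/\ell)$. So the linear terms in \eqref{Fm} cancel, and
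\[
|\mathcal F_\star+\mathcal F_\star^-|\les\ell^{-1}\sum_{m\in\Z}\eta_m^2+e^{-c\ell}=\tO(\dl^2).
\]
Thus $\zeta^+\zeta^-$ is constant up to a factor $1+\tO(\dl^2)$. By \eqref{tauzeta}, $\beta(h(t))=\beta(h_0)+\tO(\dl^2)$.

Together with \eqref{bt} and Lemma \ref{LEM:modes}, this shows
\begin{equation}\label{concl}
\big\|h(t)-Ph_0-\cR[(b_n(h_0)e^{-i\Omega_nt})_n]\big\|_X=\tO(\dl^2).
\end{equation}
The constants depend neither on the time interval nor on $C_0$. If $C_0$ is large, it follows that
\[
\|h(t)\|_X\le C\Ld^2\dl+\Ld^C\dl^2\le\tfrac12\Ld^3\dl .
\]
For fixed $\ell$ the $X$ norm is equivalent to the $L^2$ norm, so $\|h(t)\|_X$ is continuous in $t$. Hence \eqref{small} and \eqref{concl} hold for all $t\in\R$.

Finally, approximate a general initial datum in $L^2$ by smooth ones. By \eqref{freq}, the numbers $v$, $\omega$ and each $\Omega_n$ converge along a diagonal subsequence. For each fixed $t$, \eqref{concl} passes to the limit by $L^2$ well-posedness and dominated convergence. The bounds \eqref{freq} pass to the limit as well. \qed

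\section{Radiation of macroscopic mass}

In this section the radiation may have any bounded mass, provided that it is spread out initially.

\begin{proposition}\label{PROP:line}
For every $m>0$ there are $\eta,R,\ell_0>0$ with the following property. Let $\ell\ge\ell_0$, and let $u$ solve \eqref{NLS} with
\[
u(0)=Q+h_0,\qquad\|h_0\|_2<m,\qquad\sup_x\|h_0\|_{L^2(x,x+1)}<\eta .
\]
Then there is $v\in\R$ such that $\int_{|x-vt|\le R}|u(t,x)|^2dx\ge R^{-2}$ for all $t\in\R$.
\end{proposition}

\subsection{Almost additivity of Floquet solutions}
Let $u$ be any smooth solution, and use the Lax pair in the fixed frame. For $\xi,\xi'\in\R^2$, let $\Theta(\xi',\xi)$ be the transfer matrix from the space-time point $\xi$ to $\xi'$. Let $N(\xi)$ be the traceless part of the monodromy matrix over $[x,x+\ell]$ at time $t$, where $\xi=(x,t)$. Given $k$ and a root $y\ne0$ of $y^2=\Delta^2-1$, take $\psi\ne0$ with $N(0)\psi=y\psi$, and put
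\[
\mathfrak c(\xi)=\log\big(|\Theta(\xi,0)\psi|/|\psi|\big).
\]

\begin{lemma}\label{LEM:add}
If $\Im k>0$, then for all $\xi,\xi'\in\R^2$,
\[
|\mathfrak c(\xi+\xi')-\mathfrak c(\xi)-\mathfrak c(\xi')|\le\log\big(e^{\ell\Im k}/|y|^2\big).
\]
\end{lemma}

\begin{proof}
The range of $N(\xi)+y$ is spanned by $\Theta(\xi,0)\psi$. So, with operator norms,
\begin{align*}
\mathcal U(k,y)&:=|\Theta(\xi+\xi',\xi)(N(\xi)+y)|\;|\Theta(0,\xi')(N(\xi')+y)|\\
&=e^{\mathfrak c(\xi+\xi')-\mathfrak c(\xi)-\mathfrak c(\xi')}|N(\xi)+y|\,|N(\xi')+y| .
\end{align*}
By the first line, $\log\max_\pm\mathcal U(k,\pm y)-\ell\Im k$ is subharmonic in $k$. The zeros of $y^2$ are removable singularities, since the function is locally bounded above. For real $k$, the matrix $\Theta$ is unitary and $|N|=|y|\le1$, so $\mathcal U\le4$.

On $\mathcal C_j$, Lemma \ref{LEM:asy} gives $\mathfrak c(x,t)=\pm\Re(ikx/2-ik^2t/2)+O(1)$, with the sign determined by $y$. The linear parts cancel in the second line. Hence our subharmonic function is bounded above on the upper halves of the $\mathcal C_j$, uniformly in large $j$. By the maximum principle it is bounded above in the upper half-plane. By the Phragm\'en--Lindel\"of principle it is then at most $\log4$.

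Since $|N+y|\ge2|y|$, this proves the upper bound. For the lower bound use $\Theta(\xi,\xi+\xi')(N(\xi+\xi')+y)$ and $\Theta(\xi',0)(N(0)+y)$ instead.
\end{proof}

\subsection{Proof of Proposition \ref{PROP:line}}
First let $u$ be smooth. Implicit constants depend only on $m$.

\emph{Transfer matrices.} For $k\in\D$ and $|J|\le\ell$, put $A_J=e^{ik|J|/2}M_J$. Its columns solve
\[
\psi_1'=ik\psi_1+u\psi_2,\qquad\psi_2'=-\bar u\psi_1,\qquad\Im k\ge\tfrac12 .
\]
We need three facts.

(a) $A_J=O(1)$. Insert Duhamel's formula for $\psi_1$ into the second equation, and use Gronwall's inequality together with $\iint_{J^2}|u(x)|e^{-|x-x'|/2}|u(x')|\les\|u\|_2^2$.

(b) Suppose that $\int|u|\le r\le1$ over the first and last $R$ units of $J$. Then all entries of $A_J$ except $(A_J)_{22}$ are $O(r+e^{-R/2})$. Indeed, the two outer factors of $A_J$ are that close to $\diag(0,1)$, and the middle factor is bounded by (a).

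(c) If $u$ is small in $L^2$ on all unit subintervals of $J$, then $|(A_J)_{22}|\asymp1$. Indeed, for the second column, $\varrho=\psi_1/\psi_2$ starts at $0$ and solves $\varrho'=ik\varrho+u+\bar u\varrho^2$. A continuity argument gives $|\varrho(x)|\le2\int_Je^{-|x-x'|/2}|u(x')|dx'$. So $\log\psi_2=-\int\bar u\varrho=O(1)$.

\emph{The initial datum.} Split $[0,\ell]$ at $R_0$ and $\ell-R_0$. Choose $R_0$ large, then $\eta$ small and $\ell$ large. Apply (b) and (c) to the middle piece. On the outer pieces compare with the potential $Q$, as in \eqref{Jost}. At time zero this gives, with an arbitrarily small error $o(1)$,
\[
A_{[0,\ell]}=\frac{\mathfrak e(k)}{(k+i)^2}\begin{pmatrix}i\\k\end{pmatrix}\begin{pmatrix}-i&k\end{pmatrix}+o(1),
\]
where $\mathfrak e$ is holomorphic and $|\mathfrak e|\asymp1$. Hence, at $\xi=0$ and for $k\in\D$,
\begin{equation}\label{chi0}
2e^{ik\ell/2}\Delta=\mathfrak e\,\frac{k-i}{k+i}+o(1),\qquad2e^{ik\ell/2}\chi_-=-\mathfrak e+o(1).
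\end{equation}
So $\Delta$ has one zero $k_*$ in $\D$, which is close to $i$, and $|e^{ik\ell/2}\Delta|\asymp|k-k_*|$. Each of $\Delta\pm1$ has one zero, exponentially close to $k_*$. Call these two distinct points $\tau\pm g$.

Near them, the curve $y^2=\Delta^2-1$ is parametrized by $k=\tau+\frac12(z+g^2/z)$, and $z\mapsto g^2/z$ changes the sign of $y$. Consider the annulus
\[
\mathcal N=\{2|g|^2\le|z|\le\tfrac12\}.
\]
On $\partial\mathcal N$ we have $|y|\asymp e^{\ell\Im k/2}$.

\emph{Choice of the velocity.} Let $\Xi(\xi)$ be the mean of $\mathfrak c(\xi)$ over the outer circle of $\mathcal N$ minus its mean over the inner circle. By Lemma \ref{LEM:add}, $\Xi(\xi+\xi')-\Xi(\xi)-\Xi(\xi')=O(1)$. As in \cite{H}, the limit of $2^{-j}\Xi(2^j\xi)$ is a linear function within $O(1)$ of $\Xi$.

Its $x$-coefficient is not zero. Indeed, $\mathfrak c(j\ell,0)=j\log|\Delta+y|$, and $\log|\Delta+y|$ is positive on one circle and negative on the other. We can therefore choose $v$ so that
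\begin{equation}\label{Xi}
\Xi(vt,t)=O(1)\qquad\text{for all }t\in\R .
\end{equation}

\emph{Jensen's formula.} Let $l(\psi)=\psi_1+\psi_2$. By \eqref{chi0}, the eigenvector
\[
\psi(z)=\frac{(N(0)+y)e_-}{2\chi_-(0)}
\]
is holomorphic in $\mathcal N$, with $l(\psi)=1$ and $|\psi|\asymp1$. Fix $\xi=(vt,t)$ and let $B(z)=l(\Theta(\xi,0)\psi(z))$, which is holomorphic in $\mathcal N$. For eigenvectors $\psi,\psi^*$ of $N$ with eigenvalues $y,-y$, one has $\chi_-=y\,l(\psi)l(\psi^*)/\det(\psi,\psi^*)$. Since $\Theta$ preserves determinants,
\begin{equation}\label{BB}
B(z)B(g^2/z)=\chi_-(\xi)/\chi_-(0).
\end{equation}

Suppose that $\int_{|x-vt|\le R}|u(t)|^2<R^{-2}$, with $R$ large. By (b), the normalized monodromy matrix at $\xi$ is $\diag(0,2e^{ik\ell/2}\Delta)+O(R^{-1/2})$ throughout $\D$. This has two consequences.

First, on $\partial\mathcal N$ its eigenvectors are close to the coordinate axes. Thus $\log|B|=\mathfrak c(\xi)+O(1)$ there.

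Second, $\chi_-(\xi)$ has exactly one zero in $\D$, at distance $O(R^{-1/2})$ from $\tau$. By \eqref{BB}, $B$ has exactly one zero $z_0$ in $\mathcal N$, and $|z_0|+|g^2/z_0|\les R^{-1/2}$.

Let $j\in\Z$ be the winding number of $B$ on the inner circle. Jensen's formula in $\mathcal N$ gives
\[
\Xi(\xi)+O(1)=j\log\frac1{4|g|^2}+\log\frac1{2|z_0|}.
\]
If $j\ge0$, the right side is at least $\frac12\log R-O(1)$. If $j\le-1$, it is at most $\log|2g^2/z_0|\le-\frac12\log R+O(1)$. Both cases contradict \eqref{Xi} once $R$ is large in terms of $m$. This proves the proposition for smooth solutions.

\emph{General data.} Approximate $u(0)$ in $L^2$ by smooth data, with velocities $v_j$. If $|v_j|\to\infty$ along a subsequence, then the times $\ell/(2v_j)\to0$ give $\int_{|x-\ell/2|\le R}|u(0)|^2\ge R^{-2}$. This is false after decreasing $\eta$ and increasing $\ell_0$, which does not change $R$. So a subsequence of $v_j$ converges, and the conclusion passes to the limit. \qed

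\section{Proofs of the main theorems}\label{SEC:main}

\subsection{Proof of Theorem \ref{THM:1}}
Take $x_0,\theta_0$ from \eqref{coord}, and put $h_0=(q-Q)+aq+h$ and $b_n=b_n(h_0)$. By Proposition \ref{PROP:static} we may replace $h$ by $G$ when computing limiting probabilities.

By Lemma \ref{LEM:G}, $\int Ge^{-i\xi x}$ has variance $O(\dl_L^2\jb\xi^{-2})$ for $\xi\in\frac{2\pi}\ell\Z$, and $G(x)$ has variance $O(\eps)$. A union bound and Markov's inequality show that, with probability tending to one,
\[
\|h_0\|_X<\Ld\dl_L,\qquad\|h_0\|_{L^1(-\Ld^2,\Ld^2)}+|\alpha(h_0)|+|\beta(h_0)|=\tO(\eps^{1/2}).
\]
Apply Proposition \ref{PROP:lin} with $\dl=\Ld\dl_L$. The admissible $(v,\omega,\Omega_n)$ form a compact set, with closed graph as a function of the datum, so they can be chosen measurably. Since $\eps\ell^2\asymp L$, we have $\eps^{1/2}\les\dl_L^2$, and $Ph_0$ is absorbed into the error. This proves \eqref{main}. By \eqref{freq} and the last claim of Lemma \ref{LEM:sol}, we obtain \eqref{disp} and
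\[
v=2\jb{G,iQT}+\tO(\eps).
\]

It remains to compute covariances. Let $f$ be the periodization of $ixQ$; it lies in $\cV$ by parity. Since $(-\partial_x^2+1-2Q^2)(xQ)=2QT$, we have $\cA(f,G)=2\jb{G,iQT}$ up to an exponentially small error. This variable has variance $\frac\eps2\cA(f)=\eps(1+o(1))$.

For $z\in\C$ we have $\Re(\bar z\,b_n(G))=\jb{G,f_{n,z}}$, where $f_{n,z}$ is bounded. On $(0,\ell)$ it differs from the plane wave $z\frac{k_n+i}{k_n-i}e^{ik_nx}$ by $O(|z|)$ in $L^2$. For $n\ne m$, the definition of $k_n$ gives $\int_0^\ell e^{i(k_n-k_m)x}dx=O(1)$. So for bounded $k_n,k_m$ and fixed $z,z'$, \eqref{cov} yields
\[
\E\jb{G,f_{n,z}}\jb{G,f_{m,z'}}=\frac{\eps\ell\,\Re(z\bar z')}{2(1+k_n^2)}\mathbf 1_{\{n=m\}}+O(\eps\ell^{1/2}),\qquad\E\jb{G,f_{n,z}}\jb{G,iQT}=O(\eps).
\]
The contribution of $aq+q-Q$ to $b_n$ is $o(\dl_L)$. The joint convergence follows. \qed

\subsection{Proof of Corollary \ref{COR}}
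Fix $t$ and $f$. Put $f_t=e^{-it\partial_x^2}f$ and $f^\ld=f(\cdot/\ld)$, and regard $u$ as a periodic function on $\R$. Then
\[
\ld\int\phi(t)\bar f=\Big(\frac2{\eps\ld}\Big)^{1/2}\int u(\ld^2t)\overline{f^\ld}.
\]
We compare the last integral with $\int u(0)\overline{f_t^\ld}$, using \eqref{main} at both times.

The point $x_0$ is uniform and independent of the other parameters, and $v\ld^2t=o(\ld)$ in probability. So with high probability the soliton stays at distance at least $\ld L^{1/2}$ from the origin. It is then negligible in both integrals, and the modes may be replaced by plane waves. In the fixed frame the $n$th wave has frequency $\Omega_n+vk_n-\omega$. By \eqref{disp} and $\ld^2\les\ell$, its phase at time $\ld^2t$ differs from the free phase by $\tO(\jb{k_n}\dl_L)$.

Thus the difference of the two integrals comes from trigonometric series whose coefficients are $\tO(\jb k\dl_L^2/\ell)$ at wave number $k$. This includes the error in \eqref{main}, by the definition of the $X$ norm. By the dual form of \eqref{PP}, the mean square over $x_0$ is $\tO(\dl_L^4\ld/\ell)=o(\eps\ld)$.

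It therefore suffices to treat time zero, with Schwartz test functions. There the claim follows from Proposition \ref{PROP:static} and \eqref{cov}, which give
\[
\frac2{\eps\ld}\E\jb{G,f^\ld}\jb{G,g^\ld}\longrightarrow\Re\int_\R f\bar g
\]
for the periodized test functions, uniformly under a common translation and phase rotation. \qed

\subsection{Proof of Theorem \ref{THM:2}}
For $\gamma=1$ the number $\ld$ does not depend on $L$, and the cutoff gives $\|u(0)\|_2=O(1)$. The field in Remark \ref{REM:static}(b) satisfies $\|O_L\|_\infty=O(\sqrt{\log L})$ in probability. Hence $u(0)=e^{i\theta_0}(Q+h_0)(\cdot-x_0)$, with $\|h_0\|_2=O(1)$ and $\|h_0\|_\infty\to0$ in probability. Proposition \ref{PROP:line} gives the first claim.

For the second claim we may take $\eta$ small. By invariance, the probability that $\|u(t)-e^{i\theta}Q(\cdot-x)\|_\infty\le\eta$ for some $\theta,x$ does not depend on $t$, and it tends to one. On this event, an interval of length $2R$ can carry mass $R^{-2}$ only if its center is within a bounded distance of $x$ on $\T_\ell$. By Proposition \ref{PROP:line}, the interval centered at $x_0+vt$ carries that much mass. \qed

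\end{document}
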